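\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\begin{document}

\title{On the strict RG running of the entanglement entropy of a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the entropic F-theorem is an equality. If the entanglement entropy of a circle in a three dimensional relativistic theory is linear in the radius beyond some finite radius, the theory is conformal at all scales. Hence $F_{\rm uv}>F_{\rm ir}$ for every non-trivial renormalization group flow, and the infrared value is not reached at any finite radius. It also follows that a theory with continuous or discrete scale invariance is conformal unless its circle entropy has a logarithmic term. The argument adds a remainder to the strong subadditivity inequality for boosted circles, and builds the conformal generators out of modular Hamiltonians on null planes. It relies on the regularity properties of the entropy that underlie the F-theorem itself. We also discuss spheres in higher dimensions.
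\end{abstract}

\section{Introduction}

Zamolodchikov's theorem in two dimensions contains two statements \cite{zamo}. The c-function does not increase along the renormalization group (RG) flow, and it stays constant only if the theory is a conformal field theory (CFT). The second statement forbids flows between fixed points of equal central charge, and so excludes cycles. It is also the reason why scale invariance implies conformal invariance in two dimensions \cite{polchinski}.

In three dimensions the role of the central charge is played by the constant $F$ in the entropy of a circle, $S=c_1r-F$, which is also the free energy on a three sphere \cite{ms,jkps,chm}. Casini and Huerta derived from strong subadditivity (SSA) and Lorentz invariance that $S''(r)\le0$ \cite{ch}. Thus the function \cite{lm}
\begin{equation}
{\cal F}(r)=rS'(r)-S(r)
\end{equation}
does not increase between its ultraviolet (UV) and infrared (IR) limits, and $F_{\rm uv}\ge F_{\rm ir}$.

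This result has since been developed in several directions. Mutual information gave an intrinsic meaning to the fixed point values \cite{chmy}. The vacuum of a CFT was found to saturate SSA on the light cone \cite{ctt,lashkari}, and this Markov property led to an entropic a-theorem \cite{atheorem} and to extensions to curved space \cite{curved}. More recently the two dimensional argument has been made rigorous \cite{kf}, and the hypotheses needed in more dimensions have been isolated in operator algebraic terms \cite{rashkov}. The inequality for $F$ obtained in these works is not strict. Strict decrease is seen in examples and in perturbation theory \cite{kps}, and is often quoted as part of the theorem, but we know of no general derivation. The two dimensional reasoning is not available, since $S''$ has no known expression as the two point function of a local operator.

The relation between scale and conformal invariance is in a similar situation \cite{review}. In four dimensions there are arguments based on the dilaton \cite{dilaton}, and a recent theorem for theories with a local dilatation current \cite{openai,nakayama}. An approach through modular theory has been completed in two dimensions \cite{mt}, and its limitations in higher dimensions are displayed by the Maxwell field \cite{saba}. To our knowledge the three dimensional problem has remained open.

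In this paper we supply the second half of Zamolodchikov's theorem in three dimensions. Under the assumptions listed in the next section, we show that \emph{if ${\cal F}(r)$ is constant for $r>r_0$, with any finite $r_0$, the theory is conformal}. By this we mean that there are dilatation and special conformal generators which annihilate the vacuum, close the conformal algebra, and act on local fields in the standard way. For any theory which is not conformal we then have
\begin{equation}
F_{\rm uv}\ge{\cal F}(r)>F_{\rm ir}\qquad\textrm{for all } 0<r<\infty\,.\label{main}
\end{equation}
In particular this gives a converse to the Markov property of \cite{ctt}.

Several ingredients come from earlier work. The boosted circles are those of \cite{ch}, and the modular Hamiltonians on null planes are those of \cite{ctt}. That saturation of SSA gives a linear relation between modular Hamiltonians is well known for finite systems \cite{ruskai}. Stationarity of an entropy combination and the extraction of conformal generators from modular Hamiltonians were studied for two dimensional CFT in \cite{lin}. The second moment of the energy flux through a null plane, which appears below, is also the central object in \cite{openai,nakayama}. The main new step is to use saturation on the past and future light cones of a circle together. This gives two Abel equations for the same modular Hamiltonian, and they are compatible only if it has the conformal form.

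Section 2 collects the assumptions and the facts we need about modular Hamiltonians. In section 3 we obtain a remainder for the inequality of \cite{ch}. In section 4 we compute the modular Hamiltonian of a circle when the remainder vanishes, and in section 5 we deduce conformal invariance. Section 6 treats higher dimensions, and section 7 contains the consequences for the RG.

\section{Modular Hamiltonians of parabolas}

We consider the bosonic observables of a unitary Poincar\'e invariant quantum field theory with a unique vacuum $|0\rangle$, in signature $(+,-,-)$. Regions are identified with their causal domains. We use the Reeh-Schlieder and Bisognano-Wichmann properties, and the fact that the algebra of an increasing union of regions is generated by the algebras of its members. We write $K_X=-\log\rho_X$ for the vacuum modular Hamiltonian of a region $X$. The full modular Hamiltonian $\hat K_X=K_X-K_{\bar X}=-\log\Delta_X$ is defined without a cutoff and annihilates the vacuum.

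There are three further inputs.

(a) As in \cite{ch}, the entropy has a covariant regularization which obeys SSA for regions with boundary on a light cone, and the vacuum entropy of the wiggly circles described in section 3 tends to that of round circles. These assumptions are examined in \cite{chmy,rashkov}. We also apply SSA to states $\sigma$ prepared from the vacuum by operations away from the boundaries. For these we use the standard relation
\begin{equation}
S_\sigma(X)-S(X)=\Delta\langle K_X\rangle_\sigma-S(\sigma|\rho)_X\,,\label{first}
\end{equation}
where the last term is the relative entropy.

(b) Let $n$ be a future null vector. On the plane $n\cdot x=u$ take an affine parameter $\lambda$, with $dx/d\lambda=n$, and a transverse coordinate $x_\perp$. The region determined by the part $\lambda>\lambda_0(x_\perp)$ of the plane has \cite{ctt}
\begin{equation}
\hat K=2\pi\int dx_\perp\int_{-\infty}^{\infty}d\lambda\,(\lambda-\lambda_0(x_\perp))\,T_{nn}\,,\qquad T_{nn}=T_{\mu\nu}n^\mu n^\nu\,,\label{null}
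\end{equation}
and the complementary region has the opposite sign. This result does not require conformal invariance.

(c) The local fields are all the translation covariant operator distributions which commute with the observables at spatial separation. When smeared they are affiliated with the local algebras and generate them. As is customary, we take their commutators with modular Hamiltonians to be defined on a common invariant domain. Let $f_s(x)=s^{-3}f(x/s)$, and call ${\cal V}_\Delta$ the space of Hermitian fields such that $\|\phi(f_s)|0\rangle\|=O(s^{-\Delta})$ as $s\to0$, for every test function $f$ of compact support. Each field belongs to some ${\cal V}_\Delta$, and each ${\cal V}_\Delta$ is finite dimensional. This is the usual assumption of a discrete spectrum of UV dimensions. Note that ${\cal V}_\Delta=0$ for $\Delta<0$. Indeed, in that case $\phi(f_s*g)|0\rangle\to0$ for all $g$, so that $\phi(g)|0\rangle=0$.

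We call a local operator smooth if it is a polynomial in smeared fields, or if it is bounded and has bounded multiple commutators with the Poincar\'e generators. A smooth state localized in $X$ is a vector $\psi=A|0\rangle$, with $A$ smooth and supported in a compact part of the interior of $X$. These states are dense, even if $A$ is required to be bounded.

We will need a bound on $\hat K_X\psi$ which is uniform in the region. For $X\subset W$ one has $\Delta_X\ge\Delta_W$ \cite{modular}, that is,
\begin{equation}
(1+e^{v-\hat K_X})^{-1}\le(1+e^{v-\hat K_W})^{-1}\label{res}
\end{equation}
for all real $v$. Integration over $v$ shows that $\langle\psi|\hat K_X|\psi\rangle$ increases with $X$. We can also integrate (\ref{res}) against $2v\,dv$ over $v>0$, using
\begin{equation}
k_+^2\le\int_0^\infty\frac{2v\,dv}{1+e^{v-k}}\le k_+^2+\frac{\pi^2}{3}\,,\qquad k_+=\max(k,0)\,.
\end{equation}
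This controls the positive part of $\hat K_X$. For the negative part we use $k^2\le e^{-k}$ for $k<0$, and $\langle\psi|\Delta_X|\psi\rangle=\|A^\dagger|0\rangle\|^2$. Adding the two,
\begin{equation}
\|\hat K_XA|0\rangle\|^2\le\|\hat K_WA|0\rangle\|^2+\frac{\pi^2}{3}\|A|0\rangle\|^2+\|A^\dagger|0\rangle\|^2\,.\label{bound}
\end{equation}
When $W$ is a wedge, $\hat K_W$ is a boost generator and the right hand side is finite for smooth $A$. If regions $X_j$ increase to $X\subset W$, the resolvents of their modular operators converge strongly \cite{modular}. By (\ref{bound}) the expectation values of $\hat K_{X_j}$ in a smooth state localized in them then converge to that of $\hat K_X$.

Now take a point $y$ with $n\cdot y<u$, and let $\Pi(y,n,u)$ be the part of the future of $y$ with $n\cdot x<u$. If $n\cdot y>u$ we use the same name for the part of the past of $y$ with $n\cdot x>u$. The boundary of this region is the parabola $(x-y)^2=0$, which lies on a light cone and on a null plane at the same time. On the plane we have $(x-y)^2=2(u-n\cdot y)(\lambda-\lambda_0(x_\perp))$. Then (\ref{null}) gives in both cases
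\begin{equation}
\hat K_{\Pi(y,n,u)}=\frac{\pi}{|u-n\cdot y|}\int_{n\cdot x=u}dx_\perp d\lambda\,(x-y)^2\,T_{nn}\,.
\end{equation}
The integral of $T_{nn}$ on the plane is $n\cdot P$. The integral of $(y\cdot x)T_{nn}$ is $J(y,n)+u\,y\cdot P$, where $J(y,n)=y^\mu n^\nu J_{\mu\nu}$ is a Lorentz generator. The only operator not fixed by Poincar\'e symmetry is
\begin{equation}
Z_n(u)=-\int_{n\cdot x=u}dx_\perp d\lambda\;x^2\,T_{nn}\,,
\end{equation}
and we have
\begin{equation}
\hat K_{\Pi(y,n,u)}=-\frac{\pi}{|u-n\cdot y|}\left[Z_n(u)+2J(y,n)+2u\,y\cdot P-y^2\,n\cdot P\right]\,.\label{par}
\end{equation}
Under a translation by $w$,
\begin{equation}
e^{iw\cdot P}Z_n(u)e^{-iw\cdot P}=Z_n(u+n\cdot w)+2J(w,n)+2(u+n\cdot w)\,w\cdot P-w^2\,n\cdot P\,.\label{trans}
\end{equation}

\section{A remainder for the symmetric form of SSA}

We first recall the construction of \cite{ch}. A curve on a light cone, future or past, is specified by its radius as a function of the angle. For $r<R$ the curve
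\begin{equation}
\frac{1}{\gamma(\theta)}=\frac{\sin^2(\theta/2)}{r}+\frac{\cos^2(\theta/2)}{R}\label{gamma}
\end{equation}
is a boosted circle. Its proper radius $\sqrt{rR}$ equals the angular average $\bar\gamma$. Let $X_\varphi$ be the corresponding disk rotated by $\varphi$, and take $N$ equally spaced copies $X_i$. Repeated use of SSA gives
\begin{equation}
\sum_{i=1}^NS(X_i)\ge\sum_{i=1}^NS(\tilde X_i)\,,\label{ssa}
\end{equation}
where the radius of the wiggly circle $\tilde X_i$ at each angle is the $i$-th largest of the $N$ radii. It lies between $\gamma(\pi i/N)$ and $\gamma(\pi(i-1)/N)$. In the vacuum, the difference of the two sides divided by $N$ tends to
\begin{equation}
\delta(r,R)=S(\sqrt{rR})-\int_0^\pi\frac{d\theta}{\pi}\,S(\gamma(\theta))\ge0\,.
\end{equation}
For $R\to r$ this gives $S''\le0$.

The deficit $\delta$ is bounded by the running of ${\cal F}$. For $r\le l\le R$, the function $S(l)$ differs from $\int_r^Rds\,S''(s)(s-l)_+$ by a linear function, which does not contribute to $\delta$. Since ${\cal F}'(s)=sS''(s)$,
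\begin{equation}
\delta(r,R)=-\int_r^Rds\,S''(s)\left[\,\overline{(s-\gamma)_+}-(s-\bar\gamma)_+\right]\le-\int_r^Rds\,s\,S''(s)={\cal F}(r)-{\cal F}(R)\,.\label{deficit}
\end{equation}

To get a lower bound we consider the same combination of modular Hamiltonians,
\begin{equation}
\hat M_N=\frac1N\sum_i(\hat K_{X_i}-\hat K_{\tilde X_i})\,,\qquad
\hat M=\int_0^{2\pi}\frac{d\varphi}{2\pi}\hat K_{X_\varphi}-\int_0^\pi\frac{d\theta}{\pi}\hat K_{\gamma(\theta)}\,,
\end{equation}
where $\hat K_l$ refers to the unboosted circle of radius $l$ on the cone. No assumption about wiggles is needed here. Let $\psi$ be a smooth state localized in the disk of radius $r$. By monotonicity, $N^{-1}\sum_i\langle\psi|\hat K_{\tilde X_i}|\psi\rangle$ lies between the lower and upper Riemann sums of a bounded monotonic function of $\theta$. Hence the expectation values of $\hat M_N$ tend to those of $\hat M$, and by polarization so do the matrix elements between such states. These states are dense, and $\|\hat M_N\psi\|$ is bounded by (\ref{bound}). Therefore $\hat M_N\psi\to\hat M\psi$ weakly.

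Take two bounded Hermitian operators: $A$, smooth and inside the disk of radius $r$, and $B$, outside the disk of radius $R$, with $\|B\|\le1$. We perform the measurement with effects $(1\pm B)/2$, and according to the result we apply $U_\pm=e^{\pm i\epsilon A}$, as in the energy teleportation protocol \cite{hotta}. On the operators $O$ of the larger disk this produces the state
\begin{equation}
\tau(O)=\frac12\sum_\pm\langle0|(1\pm B)\,U_\pm^\dagger OU_\pm|0\rangle\,.
\end{equation}
It agrees with the vacuum near the boundary of any region $X$ between the two disks, so boundary terms in $K_X$ play no role. Using $[K_X,U_\pm]|0\rangle=\hat K_XU_\pm|0\rangle$ we have the finite expression
\begin{equation}
\Delta\langle K_X\rangle_\tau=\frac12\sum_\pm\langle0|(1\pm B)\,U_\pm^\dagger\hat K_XU_\pm|0\rangle\,.
\end{equation}
The relative entropy is finite too. A measurement with two outcomes has Holevo information at most $\log2$, and convexity gives $S(\tau|\rho)_X\le\Delta\langle K_X\rangle_\tau+\log2$.

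We apply (\ref{ssa}) to the mixture $\sigma=(1-\eta)\rho+\eta\tau$ and use (\ref{first}). The relative entropies of the $X_i$ are non-negative, and those of the $\tilde X_i$ are at most $S(\sigma|\rho)_R$. Dividing by $N$, taking the limit and using (\ref{deficit}), we find
\begin{equation}
{\cal F}(r)-{\cal F}(R)\ge-\eta\,m-S(\sigma|\rho)_R\,,\qquad m=\frac12\sum_\pm\langle0|(1\pm B)\,U_\pm^\dagger\hat MU_\pm|0\rangle\,.\label{remainder}
\end{equation}
The right hand side does not depend on the cutoff. For $\eta=0$ this is the inequality of \cite{ch}.

The relative entropy in (\ref{remainder}) is $o(\eta)$ for small $\eta$. To see this we use the identity \cite{op}
\begin{equation}
\eta\,S(\tau|\rho)=S(\sigma|\rho)+\eta\,S(\tau|\sigma)+(1-\eta)\,S(\rho|\sigma)\,.
\end{equation}
It gives $S(\sigma|\rho)/\eta\le S(\tau|\rho)-S(\tau|\sigma)$, and $\liminf_{\eta\to0}S(\tau|\sigma)\ge S(\tau|\rho)$ by lower semicontinuity. The remainder is therefore strictly positive for small $\eta$ whenever $m<0$. On the other hand,
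\begin{equation}
m=i\epsilon\,\langle0|B\hat MA|0\rangle+O(\epsilon^2)\,,
\end{equation}
where the error is controlled by applying (\ref{bound}) to $U_\pm-1\mp i\epsilon A$. The sign of $\epsilon$ is at our disposal. Thus ${\cal F}(r)>{\cal F}(R)$ unless $\langle0|B\hat MA|0\rangle$ vanishes for all $A$ and $B$.

The vectors $B|0\rangle$ span a dense set, so in the latter case $\hat MA|0\rangle=0$. Since $\hat M$ is Hermitian and the $A|0\rangle$ also span a dense set, this extends to field polynomials. We conclude that
\begin{equation}
{\cal F}(r)={\cal F}(R)\quad\Longrightarrow\quad\hat M\psi=0\label{markov}
\end{equation}
for every smooth state localized in the smaller disk. This holds on any future or past light cone and in any frame.

\section{Circles in 2+1 dimensions}

From now on we suppose ${\cal F}(r)$ is constant for $r>r_0$. Call $(a,b)$ the causal diamond with tips on the time axis at $t=a$ and $t=b$. It corresponds to a circle of radius $(b-a)/2$. Fix a smooth state $\psi$ localized in a diamond $(a_0,b_0)$ with $b_0-a_0\ge2r_0$. For $a<a_0$, $b>b_0$ and $n=(1,\cos\varphi,\sin\varphi)$ define
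\begin{equation}
k(a,b)=\langle\psi|\hat K_{(a,b)}|\psi\rangle\,,\quad E=\langle\psi|P_0|\psi\rangle\,,\quad z_n(u)=\langle\psi|Z_n(u)|\psi\rangle\,,\quad z=\int_0^{2\pi}\frac{d\varphi}{2\pi}\,z_n\,.
\end{equation}
By (\ref{bound}), (\ref{par}) and covariance, $z_n(u)$ is finite and smooth for $u$ outside $[a_0,b_0]$. Monotonicity gives
\begin{equation}
k(a_0,b_0)\le k(a,b)\le\pi(b-a)E\,,\label{growth}
\end{equation}
where the upper bound is the average over the wedges tangent to the circle.

We apply (\ref{markov}) on the future cone of $y=(a,\vec0)$, with $r=(b-a)/2$, and let $R\to\infty$. The future tip of the boosted diamond $X_\varphi$ is at $(b,\vec0)+(R-r)n$. Hence $X_\varphi$ increases to $\Pi(y,n,b)$, whose modular Hamiltonian is known. The radii (\ref{gamma}) increase to $r/\sin^2(\theta/2)$. Monotone convergence and the angular average of (\ref{par}) give
\begin{equation}
\int_0^\pi\frac{d\theta}{\pi}\;k\Big(a,\,a+\frac{b-a}{\sin^2(\theta/2)}\Big)=-\frac{\pi}{b-a}\left[z(b)+a(2b-a)E\right]\,.\label{mean}
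\end{equation}
The past cone of $(b,\vec0)$ gives the time reflected equation.

Let $b'$ be the second argument of $k$ in (\ref{mean}). The average of $1/(b'-a)$ over $\theta$ is $1/(2(b-a))$. It follows that the function $-2\pi abE/(b-a)$ accounts for the term with $E$ on the right hand side. We then write
\begin{equation}
k(a,b)=-\frac{2\pi abE}{b-a}+(b-a)\,g(a,b)\,,
\end{equation}
and $g$ is bounded because of (\ref{growth}). Changing variables with $|d\theta|=\sqrt{b-a}\,db'/((b'-a)\sqrt{b'-b})$, the two equations become
\begin{equation}
\int_b^\infty db'\,\frac{g(a,b')}{\sqrt{b'-b}}=-\frac{\pi^2z(b)}{(b-a)^{3/2}}\,,\qquad
\int_{-\infty}^ada'\,\frac{g(a',b)}{\sqrt{a-a'}}=-\frac{\pi^2z(a)}{(b-a)^{3/2}}\,.\label{abel}
\end{equation}
The integrals converge absolutely, since $k$ is bounded below and (\ref{mean}) is finite.

These are Abel transforms of the same function in two different variables, and the transforms must commute. To avoid a divergence at infinity, we take test functions $\xi(a)$ and $\chi(b)$ with compact supports in $a<a_0$ and $b>b_0$, and with zero integral. The functions
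\begin{equation}
\tilde\xi(a')=\int_{a'}^\infty\frac{da\,\xi(a)}{\sqrt{a-a'}}\,,\qquad\tilde\chi(b')=\int_{-\infty}^{b'}\frac{db\,\chi(b)}{\sqrt{b'-b}}
\end{equation}
then decay as $|a'|^{-3/2}$ and $|b'|^{-3/2}$. Thus $I=\int da'db'\,\tilde\xi(a')\tilde\chi(b')g(a',b')$ converges absolutely and can be computed in either order. Using (\ref{abel}) and $\int_0^\infty dv\,v^{-1/2}(L+v)^{-3/2}=2/L$ we get
\begin{equation}
-\frac{I}{2\pi^2}=\int da\,db\,\xi(a)\chi(b)\,\frac{z(b)}{b-a}=\int da\,db\,\xi(a)\chi(b)\,\frac{z(a)}{b-a}\,.
\end{equation}
Since $\xi$ and $\chi$ are arbitrary derivatives of test functions,
\begin{equation}
\partial_a\partial_b\,\frac{z(b)-z(a)}{b-a}=0\,.\label{compat}
\end{equation}
Hence $z(b)-z(a)=(b-a)(p(a)+q(b))$ for some functions $p$ and $q$. Applying $\partial_a\partial_b$ gives $p'(a)=q'(b)$, so $p(a)+q(b)=z_1+z_2(a+b)$ with constant coefficients. It follows that
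\begin{equation}
z(t)=z_0+z_1t+z_2t^2\,,
\end{equation}
with the same polynomial for $t<a_0$ and $t>b_0$.

The coefficient $z_2$ vanishes. Consider the first integral in (\ref{abel}) at fixed $a$ and large $b$. The range $b<b'<(1+\varepsilon)b$ contributes at most $2\sqrt{\varepsilon b}\,\sup|g|$. The rest tends to zero, because $\int^\infty db'|g|/\sqrt{b'}$ converges. The integral is then $o(\sqrt b)$, while the right hand side is $-\pi^2z_2\sqrt b+o(1)$.

With $z$ linear, substitution shows that (\ref{mean}) is solved by
\begin{equation}
k(a,b)=-\frac{\pi}{b-a}\left[2z_0+(a+b)z_1+2abE\right]\,.\label{solution}
\end{equation}
The Abel transform is injective, so $k$ has this form almost everywhere, and by monotonicity everywhere.

We can now remove the angular average in $z$. The region $\Pi((a,\vec0),n,u)$ contains the diamond $(a,u)$. It is also an increasing union of diamonds, each contained in some $(a,b)$. Its modular energy therefore lies between $k(a,u)$ and $k(a,\infty)=-\pi(z_1+2aE)$, and these differ by $O(1/u)$. Comparing with (\ref{par}), we see that $z_n(u)-z_1u$ is bounded as $u\to\infty$, uniformly in $\varphi$.

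On the other hand, the argument leading to (\ref{solution}) applies to the parallel axis through any point $\vec w$. By (\ref{trans}), the function
\begin{equation}
\int_0^{2\pi}d\varphi\;z_n(t-w^1\cos\varphi-w^2\sin\varphi)
\end{equation}
is linear in $t$ for $t>b_0+|\vec w|$. Acting with $\partial_t^2(\partial_{w^1}\pm i\partial_{w^2})^j$ at $\vec w=0$ shows that each Fourier mode of $z_n(u)$ in $\varphi$ is a polynomial for $u>b_0$. The modes of $z_n(u)-z_1u$ are bounded polynomials, and hence constants.

We have found that, on smooth states localized in $(a_0,b_0)$,
\begin{equation}
Z_n(u)=C(n)-2uD\,,\qquad u>b_0\,,\label{linear}
\end{equation}
with $D$ independent of $n$. The passage from expectation values to operators follows from polarization, (\ref{bound}) and density. Enlarging the diamond does not change the coefficients. Thus $D$ and $C(n)$ are Hermitian operators defined on all smooth local states, and they annihilate the vacuum. The family $Z_n(u)$ is Lorentz covariant and homogeneous of degree one in $(n,u)$. Then $D$ is a scalar and $C(n)$ is covariant.

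For a future unit vector $e$ we define $C(e)$ as the average of $C(n)$ over the null vectors with $n\cdot e=1$, and we extend it homogeneously to all future timelike vectors. We do not know yet that it is linear in $e$. Inserting (\ref{linear}) in (\ref{trans}) and averaging, the translated operators are
\begin{eqnarray}
D_w&\equiv&e^{iw\cdot P}De^{-iw\cdot P}=D-w\cdot P\,,\label{dt}\\
C_w(e)&\equiv&e^{iw\cdot P}C(e)e^{-iw\cdot P}\nonumber\\
&=&C(e)-2(e\cdot w)D+2J(w,e)+2(e\cdot w)\,w\cdot P-w^2\,e\cdot P\,.\label{ct}
\end{eqnarray}
Finally, (\ref{solution}) says that the diamond with tips $w+ae$ and $w+be$, where $e^2=1$ and $b-a>2r_0$, has
\begin{equation}
\hat K=\frac{2\pi}{b-a}\left[-C_w(e)+(a+b)D_w-ab\;e\cdot P\right]\label{ball}
\end{equation}
on the smooth states localized in it. This has the form known for a CFT \cite{hl,chm}.

The meaning of (\ref{linear}) can be seen from the conservation of the stress tensor. Up to terms at infinity it gives $Z_n''(u)=-2\int dx_\perp d\lambda\,T^\mu_\mu$. The linearity of the entropy thus leads to the vanishing of the trace integrated on null planes. We will not need this interpretation.

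\section{Conformal generators}

It remains to show that $D$ and $C(e)$ act locally and close the conformal algebra. Let $Q$ be one of these operators and $A$ a smooth local operator. Take a diamond of radius greater than $r_0$, with axis parallel to $e$, which contains the support of $A$. By moving its tips slightly inwards we can solve (\ref{ball}) for $Q$. This expresses $Q$, on states localized in the smaller diamonds, as a real linear combination of Poincar\'e generators and of the modular Hamiltonians of these diamonds.

A modular flow preserves the algebra of its region. Hence there is an operator $\delta_QA$, localized in the diamond, with $\delta_QA|0\rangle=iQA|0\rangle$. Local operators are determined by their action on the vacuum, so $\delta_QA$ does not depend on the diamond chosen. Taking one large enough to contain any given set of operators, we see that $\delta_Q$ obeys the Leibniz rule. That is, $\delta_QA=i[Q,A]$ on all smooth local states.

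The restriction to large diamonds does not spoil locality. In the rest frame of $e$, let $(t,\vec x)$ be spatially separated from the origin. Take the disk at time zero with center $-L\vec x/|\vec x|$ and radius $L+\varepsilon$, where $0<\varepsilon<|\vec x|-|t|$. It contains the origin and is spatial to $(t,\vec x)$ for any $L>0$. Therefore $[Q,\phi(x)]$ commutes with the observables spatial to $x$. By (c), the translation covariant distributions
\begin{equation}
(\mathsf d\,\phi)(x)=i[D_x,\phi(x)]\,,\qquad(\mathsf c_e\phi)(x)=i[C_x(e),\phi(x)]\label{action}
\end{equation}
are local fields. Together with (\ref{dt}) and (\ref{ct}) these are the usual transformation laws. For example, $i[D,\phi]=x\cdot\partial\phi+\mathsf d\,\phi$.

Let us count dimensions. Take $\phi\in{\cal V}_\Delta$, and let $f$ be supported in the diamond $(-1,1)$, which is no loss of generality. The state $\psi_s=\phi(f_s)|0\rangle$ is localized in $(-s-2r_0,s)$, so (\ref{linear}) holds on it for all $u>s$, however small $s$ is. We use the regions $\Pi((-2s,\vec0),n,u)$ with $u=2s$ and $u=3s$. Each is contained in a wedge whose modular Hamiltonian is a fixed combination of $J_{\mu\nu}$ and $sP_\mu$. The space ${\cal V}_\Delta$ is a finite dimensional representation of the Lorentz group, so these generators acting on $\psi_s$ give vectors of norm $O(s^{-\Delta})$. Then (\ref{bound}) and (\ref{par}) give $\|Z_n(u)\psi_s\|=O(s^{1-\Delta})$ for both values of $u$, uniformly in $\varphi$. Solving (\ref{linear}), and repeating the argument in any frame,
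\begin{equation}
\|D\psi_s\|=O(s^{-\Delta})\,,\qquad\|C(e)\psi_s\|=O(s^{1-\Delta})\,.
\end{equation}
When (\ref{action}) is smeared with $f_s$, each power of $x$ coming from (\ref{dt}) and (\ref{ct}) gives a factor $s$, and each $P$ a factor $1/s$. Hence
\begin{equation}
\mathsf d:{\cal V}_\Delta\to{\cal V}_\Delta\,,\qquad\mathsf c_e:{\cal V}_\Delta\to{\cal V}_{\Delta-1}\,.\label{lower}
\end{equation}

Now suppose a Hermitian operator $G$ annihilates the vacuum, commutes with $P$, and $i[G,\cdot\,]$ maps each ${\cal V}_\Delta$ to ${\cal V}_{\Delta-1}$. Then $G=0$. In fact, $G^j\phi(f)|0\rangle=0$ for large $j$, because there are no fields of negative dimension. The identity $\|G^j\psi\|^2=\langle\psi|G^{2j}|\psi\rangle$ allows us to reduce the power to $j=1$. Thus the local field $[G,\phi]$ annihilates the vacuum and vanishes, and so does $G$ on all states created by fields.

We apply this observation in turn to
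\begin{equation}
G_1=C(e+e')-C(e)-C(e')\,,\qquad G_2=i[D,C(e)]+C(e)\,,\qquad G_3=i[C(e),C(e')]\,.
\end{equation}
All three lower the dimension by at least one unit, according to (\ref{lower}). Their commutators with $P$ follow from the first order terms of (\ref{dt}) and (\ref{ct}),
\begin{equation}
i[D,P_\mu]=P_\mu\,,\qquad i[w\cdot P,C(e)]=-2(e\cdot w)D+2J(w,e)\,.\label{alg1}
\end{equation}
The second expression is linear in $e$. Then $G_1$ commutes with $P$ and vanishes, and $C(e)=e^\mu C_\mu$ with $C_\mu$ a vector. The same expression commutes with $D$, so the Jacobi identity gives $[P_\mu,i[D,C(e)]]=-[P_\mu,C(e)]$. Then $G_2$ commutes with $P$ and vanishes. Lastly, the Jacobi identity expresses $[P_\mu,G_3]$ through $[D,C]$ and $[J,C]$. These now have the same values as in the conformal algebra, where the combination is zero. Then $G_3$ vanishes too, and
\begin{equation}
i[D,C_\mu]=-C_\mu\,,\qquad[C_\mu,C_\nu]=0\,.\label{alg2}
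\end{equation}

Equations (\ref{alg1}) and (\ref{alg2}) complete the Poincar\'e algebra to the conformal algebra. The generators annihilate the vacuum and act as in (\ref{action}), so all correlators obey the conformal Ward identities. In particular $\mathsf d$ is a finite matrix on each ${\cal V}_\Delta$, and the dilatation identity integrates to
\begin{equation}
\langle0|(\mu^{\mathsf d}\phi_1)(\mu x_1)\cdots(\mu^{\mathsf d}\phi_j)(\mu x_j)|0\rangle=\langle0|\phi_1(x_1)\cdots\phi_j(x_j)|0\rangle\,,\qquad\mu>0\,.
\end{equation}
The theory is a CFT and coincides with its own UV and IR limits.

If ${\cal F}(r_0)=F_{\rm ir}$ for some $r_0$, monotonicity makes ${\cal F}$ constant for $r>r_0$, and the above applies. This establishes (\ref{main}) for every theory which is not conformal.

\section{Spheres in higher dimensions}

In four space-time dimensions the wiggly spheres can be replaced by round ones only in the difference $\Delta S$ between the entropy and that of the UV fixed point. The resulting inequality is \cite{atheorem}
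\begin{equation}
r\,\Delta S''(r)-\Delta S'(r)\le0\,.\label{four}
\end{equation}
Suppose it is saturated for $r>r_0$. Then $\Delta S$ is an area term plus a constant, and its deficit $\delta(r,R)$ vanishes. The UV theory saturates (\ref{ssa}), so this is also the deficit of the full entropy. The argument of section 3 then gives $\hat M\psi=0$, with averages taken over the sphere.

Now $\sin^2(\theta/2)$ is uniformly distributed in $(0,1)$. Writing $k=-2\pi abE/(b-a)+(b-a)^2g$, the equations (\ref{abel}) are replaced by
\begin{equation}
\int_b^\infty db'\,g(a,b')=-\frac{\pi z(b)}{(b-a)^2}\,,\qquad\int_{-\infty}^ada'\,g(a',b)=-\frac{\pi z(a)}{(b-a)^2}\,.
\end{equation}
Equating the two expressions for $g$ obtained by differentiation,
\begin{equation}
z(b)-z(a)=\frac{b-a}{2}\left(z'(a)+z'(b)\right)\,.
\end{equation}
Again $z$ is a single quadratic polynomial, and $z_2=0$ because the first integral tends to zero at large $b$. The remaining steps are the same, with spherical harmonics in place of Fourier modes. Thus only a CFT can saturate (\ref{four}) at all large radii.

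This falls short of a strict a-theorem, since equal anomaly coefficients only imply that (\ref{four}) is saturated asymptotically. In five or more dimensions there is a further obstacle. The average in (\ref{mean}) then converges even if $k$ grows linearly with the radius, and our argument for $z_2=0$ does not apply.

\section{Final remarks}

With the usual identification of the limits of ${\cal F}$ with the fixed point values \cite{lm,chmy}, every non-trivial flow in three dimensions strictly lowers $F$. There are no flows between fixed points with the same $F$, and no closed chains of flows. The non-strict inequality left both possibilities open. The result (\ref{main}) itself involves only differences of ${\cal F}$, and is not affected by an additive ambiguity in its definition.

There is also a consequence for scale invariance. Suppose a dilatation by a single factor $\mu>1$ is a symmetry of the local algebras and of the vacuum. This covers scale invariant theories as well as limit cycles. The function $S''$ is universal, so $r^2S''(r)$ is invariant under $r\to\mu r$. Then
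\begin{equation}
{\cal F}(r)-{\cal F}(\mu r)=-\int_r^{\mu r}ds\,s\,S''(s)=\beta\log\mu\,,
\end{equation}
with $\beta\ge0$ independent of $r$. If $\beta>0$ the entropy contains a term $\beta\log r$, and ${\cal F}$ is unbounded at both ends. If $\beta=0$ the function ${\cal F}$ is constant. Therefore, under the assumptions of section 2, \emph{a three dimensional theory with continuous or discrete scale invariance and finite $F$ is conformal}. No dilatation current is required. The standard example of scale without conformal invariance, the free Maxwell field \cite{maxwell,saba}, is consistent with this statement, since it has a logarithmic term with $\beta=1/2$ \cite{agon}.

Our derivation inherits the status of the entropic F-theorem. The properties of the regularized entropy in (a) and the domain assumption in (c) have not been derived from axioms. We have obtained conformal symmetry at the level of the algebra and the Ward identities, and have not considered its integration to a group action on the local algebras.

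Two questions remain. We have not excluded that ${\cal F}$ is constant on a bounded range of radii, because the parabolas are reached only through arbitrarily large circles. Also, the remainder (\ref{remainder}) involves modular Hamiltonians of circles, which are not known away from fixed points. It would be useful to turn it into a lower bound on $F_{\rm uv}-F_{\rm ir}$ in terms of the left hand side of (\ref{compat}), which is determined by correlators of the stress tensor.

\begin{thebibliography}{99}
\bibitem{zamo} A. B. Zamolodchikov, JETP Lett. {\bf 43} (1986) 730.
\bibitem{polchinski} J. Polchinski, Nucl. Phys. B {\bf 303} (1988) 226.
\bibitem{ms} R. C. Myers and A. Sinha, arXiv:1006.1263.
\bibitem{jkps} D. L. Jafferis, I. R. Klebanov, S. S. Pufu and B. R. Safdi, arXiv:1103.1181.
\bibitem{chm} H. Casini, M. Huerta and R. C. Myers, arXiv:1102.0440.
\bibitem{ch} H. Casini and M. Huerta, ``On the RG running of the entanglement entropy of a circle,'' Phys. Rev. D {\bf 85} (2012) 125016, arXiv:1202.5650.
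\bibitem{lm} H. Liu and M. Mezei, arXiv:1202.2070.
\bibitem{chmy} H. Casini, M. Huerta, R. C. Myers and A. Yale, ``Mutual information and the F-theorem,'' arXiv:1506.06195.
\bibitem{ctt} H. Casini, E. Test\'e and G. Torroba, ``Modular Hamiltonians on the null plane and the Markov property of the vacuum state,'' arXiv:1703.10656. Our (\ref{null}) is their eq. (1.7).
\bibitem{lashkari} N. Lashkari, arXiv:1704.05077.
\bibitem{atheorem} H. Casini, E. Test\'e and G. Torroba, arXiv:1704.01870.
\bibitem{curved} N. Abate and G. Torroba, arXiv:2411.08961; N. Abate, I. Salazar and G. Torroba, arXiv:2603.10117.
\bibitem{kf} J. Kudler-Flam, ``Proof of the entropic $c$-theorem,'' arXiv:2610.40874.
\bibitem{rashkov} R. C. Rashkov, arXiv:2612.28557.
\bibitem{kps} I. R. Klebanov, S. S. Pufu and B. R. Safdi, arXiv:1105.4598.
\bibitem{review} Y. Nakayama, ``Scale invariance vs conformal invariance,'' arXiv:1302.0884.
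\bibitem{dilaton} Z. Komargodski and A. Schwimmer, arXiv:1107.3987; M. A. Luty, J. Polchinski and R. Rattazzi, arXiv:1204.5221; A. Dymarsky, Z. Komargodski, A. Schwimmer and S. Theisen, arXiv:1309.2921.
\bibitem{openai} OpenAI, ``Scale and conformal symmetry in four-dimensional operational quantum field theory,'' preprint, September 2026, github.com/openai/math.
\bibitem{nakayama} Y. Nakayama, arXiv:2611.39283.
\bibitem{mt} V. Morinelli and Y. Tanimoto, Commun. Math. Phys. {\bf 371} (2019) 619.
\bibitem{saba} H. Casini and L. Saba, arXiv:2612.09766.
\bibitem{ruskai} M. B. Ruskai, J. Math. Phys. {\bf 43} (2002) 4358.
\bibitem{lin} T.-C. Lin and J. McGreevy, arXiv:2303.05444.
\bibitem{modular} H. J. Borchers, J. Math. Phys. {\bf 41} (2000) 3604; E. Witten, arXiv:1803.04993. For increasing sequences of algebras see also C. D'Antoni, S. Doplicher, K. Fredenhagen and R. Longo, Commun. Math. Phys. {\bf 110} (1987) 325.
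\bibitem{hotta} M. Hotta, Phys. Rev. D {\bf 78} (2008) 045006.
\bibitem{op} M. Ohya and D. Petz, \emph{Quantum Entropy and Its Use}, Springer (1993).
\bibitem{hl} P. D. Hislop and R. Longo, Commun. Math. Phys. {\bf 84} (1982) 71.
\bibitem{maxwell} S. El-Showk, Y. Nakayama and S. Rychkov, arXiv:1101.5385.
\bibitem{agon} C. A. Ag\'on, M. Headrick, D. L. Jafferis and S. Kasko, arXiv:1310.4886.
\end{thebibliography}

\end{document}
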